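\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}

\begin{document}

\title[Metric Rosenthal inequalities and snowflakes]{Metric Rosenthal inequalities, the Kruglov operator and snowflakes of $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $2<q\le p<\infty$ and $0<\theta\le1$. We prove that the metric space
$(L_q,\|x-y\|_q^\theta)$ embeds bi-Lipschitzly into $L_p$ only when
$\theta=q/p$. In particular, for $p>2$ no proper snowflake of $L_p$ embeds
into $L_p$. We also find the order of growth of the $L_p$-distortion of the
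snowflakes of $\ell_q^d$, up to a logarithmic factor when $\theta p=2$.
The main tool is a two-sided nonlinear form of Rosenthal's inequality. It
compares the increment of a function along a Poisson vector with the disjoint
sum of its increments along single jumps. The best constant in its upper half
has the order of the norm of the Kruglov operator in $L_p$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

For a metric space $(M,d)$ and $0<\theta\le1$, the \emph{$\theta$-snowflake}
$M^\theta$ is the set $M$ with the metric $d^\theta$. Given
$1\le p,q<\infty$, call $\theta$ \emph{admissible} if there are a map
$f\colon L_q\to L_p$ and a constant $\Lambda$ such that
\begin{equation}\label{snow}
\|x-y\|_q^\theta\le\|f(x)-f(y)\|_p\le\Lambda\|x-y\|_q^\theta
\qquad(x,y\in L_q).
\end{equation}
If $q\le2$, then every snowflake of $L_q$ is isometric to a subset of $L_q$
\cite{Sch,BDK}, so the admissible exponents fill an interval with left
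endpoint $0$. If $q>\max\{2,p\}$, there are none, by the theory of metric
cotype \cite{MN2}. In the remaining range $2<q\le p$, Mendel and Naor
\cite{MN1} showed that $\theta=q/p$ is admissible. Naor and Schechtman
\cite{NS} conjectured, and Naor \cite{Na} proved, that no larger exponent is
admissible. To the best of our knowledge, the exponents below $q/p$ have
remained undecided. The basic case is $q=p$:
\[
\text{if $p>2$ and $0<\theta<1$, does $L_p^\theta$ embed bi-Lipschitzly into $L_p$?}
\]
For background on this question and its variants see \cite{AB,Es,Na2,NS}.

Our aim is to settle this problem. The answer is negative, and for
$2<q\le p$ the exponent $q/p$ is the only admissible one. We prove more. If
$q>2$, $p\ge2$, and $f\colon\ell_q\to L_p$ is any uniformly continuous map,
then its moduli of compression and expansion satisfy
\begin{equation}\label{sep}
\sup_{u>0}\frac{\rho_f(u)}{u^{q/p}}\le C(p,q)\inf_{v>0}\frac{\omega_f(v)}{v^{q/p}}.
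\end{equation}
We also determine, up to factors independent of $d$, the least distortion with
which $(\ell_q^d)^\theta$ embeds into $L_p$. The one exception is
$\theta p=2$, where our two bounds differ by a factor $\ln d$. For example,
when $q=p$ and $\theta>2/p$ this distortion is of order $d^{(1-\theta)/p}$.

Our approach comes from the work of Astashkin and Sukochev \cite{AS} on
Rosenthal's inequality \cite{Ros}. They pass from a sum of independent random
variables to a Poisson integral of the disjoint sum of its terms. This
integral is a linear operator $K$, the Kruglov operator, and its norm gives
the order of the best constant. For $L_p$ this order is $p/\ln p$, as was
first shown in \cite{JSZ}. We use the same device inside a nonlinear function
$f$ on the torus $\T^N$. Let $\Pi_t$ be the Poisson integral of the disjoint
sum of the half-periods $\pi e_1,\dots,\pi e_N$, each taken with mass $t$.
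We show that the two quantities
\begin{equation}\label{two}
\|f(x+\Pi_t)-f(x)\|_p\qquad\text{and}\qquad
\Bigl(t\sum_{j=1}^N\|f(x+\pi e_j)-f(x)\|_p^p\Bigr)^{1/p}
\end{equation}
are equivalent up to an increment of $f$ along a short Gaussian vector, which
takes the place of the variance term in Rosenthal's inequality. For maps
defined on $\ell_q$ with $q>2$, the Gaussian term disappears as $N\to\infty$.
What is left is a nonlinear counterpart of the Kadec--Pe{\l}czy\'nski
alternative \cite{KP}: increments in different coordinates behave as if they
were disjointly supported.

The estimate of the first quantity in \eqref{two} by the second is a relative
of the metric $X_p$ inequalities of \cite{NS,Na}. Those inequalities involve
short steps in place of the jumps $\pi e_j$, which causes a loss for H\"older
maps. The opposite estimate is obtained from the adjoint of $K$, and it is the
one that excludes the exponents $\theta<q/p$. Both are proved in
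Section~\ref{sec3}. Section~\ref{sec4} contains the applications to
embeddings. Section~\ref{sec5} treats Schatten classes and finite metric
spaces.

\section{Preliminaries}\label{sec2}

\subsection{Moduli and distortion}\label{sub21}
We write $L_p$ for the real space $L_p[0,1]$. For a map $f\colon X\to Y$
between Banach spaces and $u>0$, put
\[
\rho_f(u)=\inf_{\|x-y\|\ge u}\|f(x)-f(y)\|,\qquad
\omega_f(u)=\sup_{\|x-y\|\le u}\|f(x)-f(y)\|.
\]
If $f$ is uniformly continuous, then $\omega_f(0+)=0$. Dividing a segment into
equal parts, we see that $\omega_f$ is finite and that
\begin{equation}\label{subadd}
\omega_f(\lambda u)\le\lceil\lambda\rceil\,\omega_f(u)\le(1+\lambda)\,\omega_f(u)
\qquad(\lambda,u>0).
\end{equation}
For a metric space $M$, we denote by $c_Y(M)$ the infimum of those $\Lambda$
for which some $f\colon M\to Y$ satisfies
$d(x,y)\le\|f(x)-f(y)\|\le\Lambda\, d(x,y)$ for all $x,y\in M$. We abbreviate
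$c_{L_p}$ to $c_p$. The relation $A\lesssim B$ means that $A\le CB$ with $C$
depending only on $p,q,\theta$, and $A\asymp B$ means $A\lesssim B\lesssim A$.

We shall use three known isometric embeddings. First, $\ell_2$ embeds linearly
into $L_p$. Second, $\ell_2^\theta$ embeds into $\ell_2$ \cite{Sch}. Third,
\begin{equation}\label{MN}
L_r^{r/p}\ \text{ embeds isometrically into }\ L_p\qquad(1\le r\le p),
\end{equation}
see \cite{MN1}. For $r<p$, the embedding \eqref{MN} is given, up to
normalization, by sending $\varphi\in L_r$ to the function
$(s,\lambda)\mapsto(e^{i\lambda\varphi(s)}-1)|\lambda|^{-(1+r)/p}$ on
$[0,1]\times\R$.

\subsection{The Kruglov operator}\label{sub22}
Let $\mu$ be a finite measure. The Kruglov operator sends a function $a$ to
the sum $Ka$ of its values over the points of a Poisson process with intensity
$\mu$. It takes disjointly supported functions to independent random
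variables. For Lebesgue measure on $[0,1]$ this is the operator of \cite{AS},
where it is proved that $\|K\|_{L_p\to L_p}\asymp p/\ln(p+1)$ with universal
constants.

We need the case where $\mu=\mu_t$ gives mass $t>0$ to each point of
$\{1,\dots,N\}$. Let $\eta_1,\dots,\eta_N$ be independent Poisson variables
with mean $t$. Then $Ka=\sum_ja_j\eta_j$. The centered operator
\[
K_0a=\sum_{j=1}^Na_j(\eta_j-t)
\]
has norm at most $2$ on $L_1(\mu_t)$ and is an isometry on $L_2(\mu_t)$. By
the Riesz--Thorin theorem and duality, its adjoint satisfies
\begin{equation}\label{adj}
(K_0^*\xi)_j=\frac1t\,\E[\xi(\eta_j-t)],\qquad
t\sum_{j=1}^N|(K_0^*\xi)_j|^p\le2^p\,\E|\xi|^p\qquad(2\le p<\infty).
\end{equation}

We also use the martingale form of Rosenthal's inequality with the constant
found by Hitczenko \cite{Hi}. There is a universal $C$ such that, for
$p\ge2$, every real martingale difference sequence $(d_k)$ satisfies
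\begin{equation}\label{Hit}
\Bigl\|\sum_kd_k\Bigr\|_p\le\frac{Cp}{\ln p}
\Bigl(\Bigl\|\Bigl(\sum_k\E_{k-1}d_k^2\Bigr)^{1/2}\Bigr\|_p
+\Bigl(\sum_k\|d_k\|_p^p\Bigr)^{1/p}\Bigr).
\end{equation}

\subsection{Increments of functions on the torus}\label{sub23}
Let $\T=\R/2\pi\mathbb Z$. Integrals over $\T^N$ are taken with respect to the
Haar probability measure. Throughout, $x$ and $x'$ are uniformly distributed
on $\T^N$, $\gamma$ is a standard Gaussian vector in $\R^N$, and
\[
\Pi_t=\sum_{j=1}^N\eta_j\,\pi e_j
\]
is the image under $K$ of the function $j\mapsto\pi e_j$. These four random
vectors are independent. If $Y$ is a Banach space and $Z$ is a $Y$-valued
random variable, we write $\|Z\|_p=(\E\|Z\|_Y^p)^{1/p}$. For
$f\in L_p(\T^N;Y)$ put $\Delta_jf(x)=f(x+\pi e_j)-f(x)$ and
\begin{align*}
P_t(f)&=\|f(x+\Pi_t)-f(x)\|_p, &
D_t(f)&=\Bigl(t\sum_{j=1}^N\|\Delta_jf\|_p^p\Bigr)^{1/p},\\
G_t(f)&=\|f(x+\sqrt t\,\gamma)-f(x)\|_p, &
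G_\infty(f)&=\|f(x')-f(x)\|_p.
\end{align*}
Thus $D_t(f)$ is the norm in $L_p(\mu_t\times\T^N;Y)$ of the disjoint sum of
the functions $\Delta_jf$. All these quantities are seminorms. By translation
invariance they do not increase when $f$ is convolved with a probability
measure, and
\begin{equation}\label{scale}
G_{m^2t}(f)\le m\,G_t(f)\qquad(m=1,2,\dots).
\end{equation}
Define $Q_tf(y)=\E f(y+\Pi_t)$ and $H_tf(y)=\E f(y+\sqrt t\,\gamma)$. Then
\[
\|f-Q_tf\|_p\le P_t(f),\qquad\|f-H_tf\|_p\le G_t(f).
\]
The operators $H_t$ form the heat semigroup, with Fourier multiplier
$e^{-t|k|^2/2}$. If $g$ takes values in a Hilbert space, then
\begin{equation}\label{Four}
\sum_{j=1}^N\|\Delta_jg\|_2^2=4\sum_{k\in\mathbb Z^N}\#\{j:k_j\text{ is odd}\}\,\|\hat g(k)\|^2
\le4\sum_{k\in\mathbb Z^N}\min\{N,|k|^2\}\,\|\hat g(k)\|^2 .
\end{equation}

\section{The Kruglov operator and metric Rosenthal inequalities}\label{sec3}

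This section is devoted to the comparison of the two quantities in
\eqref{two}.

\begin{theorem}\label{Ros}
Let $2\le p<\infty$, $N\ge1$, $t>0$ and $f\in L_p(\T^N;L_p)$. Then:
\begin{enumerate}
\item[(i)] $D_t(f)\le10\bigl(P_t(f)+\sqrt{tN}\,G_{1/N}(f)\bigr)$;
\item[(ii)] $P_t(f)\le\dfrac{Cp}{\ln p}\bigl(D_t(f)+G_t(f)\bigr)$, where $C$ is a universal constant.
\end{enumerate}
\end{theorem}

We may regard $f$ as a function on $\T^N\times[0,1]$. Each of the quantities
$P_t(f)$, $D_t(f)$, $G_t(f)$ is then the $L_p[0,1]$-norm of the same quantity
computed for the sections of $f$. By Minkowski's inequality, it suffices to
prove the theorem for real-valued $f$. We assume for the rest of this section
that $f$ is real-valued.

\begin{proof}[Proof of Theorem \ref{Ros}{\rm(i)}]
We write $f=Q_tf+h$ and estimate the two terms separately.

A Poisson variable $\eta$ with mean $t$ satisfies
$\E[\eta\,\psi(\eta)]=t\,\E\psi(\eta+1)$. Fix $y\in\T^N$ and put
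$\xi=f(y+\Pi_t)-f(y)$. Then
\[
\Delta_jQ_tf(y)=\E\bigl[f(y+\Pi_t+\pi e_j)-f(y+\Pi_t)\bigr]
=\frac1t\,\E[\xi(\eta_j-t)]=(K_0^*\xi)_j.
\]
Applying \eqref{adj} and integrating in $y$, we get
\begin{equation}\label{low1}
D_t(Q_tf)\le2P_t(f).
\end{equation}

The remainder satisfies $\|h\|_p\le P_t(f)$ and $G_{1/N}(h)\le2G_{1/N}(f)$.
We transfer it to $L_2$ by the Mazur map
$M(u)=|u|^{p/2}\operatorname{sgn}u$, for which
\[
|u-v|^p\le2^{p-2}|M(u)-M(v)|^2,\qquad
|M(u)-M(v)|\le\frac p2\,|u-v|\max\{|u|,|v|\}^{p/2-1}.
\]
Put $g=M(h)$ and $z=N^{-1/2}\gamma$. Since
$1-e^{-s/2}\ge\frac13\min\{1,s\}$ for $s\ge0$,
\[
\|g(x+z)-g(x)\|_2^2=2\sum_k\bigl(1-e^{-|k|^2/(2N)}\bigr)|\hat g(k)|^2
\ge\frac2{3N}\sum_k\min\{N,|k|^2\}\,|\hat g(k)|^2 .
\]
Together with \eqref{Four} and H\"older's inequality, this gives
\[
\sum_j\|\Delta_jg\|_2^2\le6N\|g(x+z)-g(x)\|_2^2
\le6N\cdot\frac{p^2}4\,G_{1/N}(h)^2\cdot2\|h\|_p^{p-2}.
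\]
Consequently,
\[
D_t(h)^p\le2^{p-2}\,t\sum_j\|\Delta_jg\|_2^2
\le3p^22^p\,\bigl(\sqrt{tN}\,G_{1/N}(f)\bigr)^2P_t(f)^{p-2}.
\]
As $(3p^22^p)^{1/p}\le8$ for $p\ge2$, we obtain
$D_t(h)\le8\max\{P_t(f),\sqrt{tN}\,G_{1/N}(f)\}$. It remains to add
\eqref{low1}.
\end{proof}

For the second part we have to control the square function of the jumps. A
direct comparison with the gradient is not available, because
$\Delta_jf(y)$ is an integral of $\partial_jf$ over a set of points that
depends on $j$. The next lemma shows that, after smoothing, the discrepancy is
bounded by the disjoint sum.

\begin{lemma}\label{square}
Let $m=\lceil\sqrt p\,\rceil$, $s=m^2t$, $F=H_{2s}f$, and
$\sigma=(t\sum_j|\Delta_jF|^2)^{1/2}$. Then
\[
\|\sigma\|_p^2\le8\,G_t(f)^2+31\,D_t(f)^2 .
\]
\end{lemma}

\begin{proof}
If $p=2$, then $\|\sigma\|_2=D_t(F)\le D_t(f)$. Let $p>2$ and let
$a=p/(p-2)$ be the exponent conjugate to $p/2$. By duality, it suffices to
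estimate $\int\sigma^2w_0$ for a smooth, strictly positive $w_0$ with
$\|w_0\|_a\le1$.

Put $w_u=H_uw_0$. Integration by parts gives
\[
\frac d{du}\int w_u^a=-\frac{a(a-1)}2\int w_u^{a-2}|\nabla w_u|^2
=-\frac4p\int|\nabla w_u^{a/2}|^2 .
\]
Since $\int w_0^a\le1$ and $s\ge pt$, there is $u\in[0,s]$ such that the
function $w=w_u$ satisfies
\begin{equation}\label{Fisher}
\|w\|_a\le1,\qquad\int|\nabla w^{a/2}|^2\le\frac p{4s}\le\frac1{4t}.
\end{equation}
Let $\varphi=H_{2s-u}f$, so that $F=H_u\varphi$. By Jensen's inequality and
the symmetry of $H_u$,
\begin{equation}\label{dual}
\int\sigma^2w_0\le t\sum_j\int|\Delta_j\varphi|^2\,w .
\end{equation}

Fix $j$. The torus is the union of the circles $\{y+\tau e_j:\tau\in\T\}$. We
write $E_j$ for the mean over such a circle. Call a circle \emph{bad} if
$\max w>2\min w$ on it, and let $B_j$ be the union of the bad circles.

On every circle, $E_j|\Delta_j\varphi|^2\le4E_j|\partial_j\varphi|^2$, by
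\eqref{Four} in dimension one. Hence on a circle that is not bad we have
$E_j(|\Delta_j\varphi|^2w)\le8E_j(|\partial_j\varphi|^2w)$. Therefore
\begin{equation}\label{good}
t\sum_j\int_{\T^N\setminus B_j}|\Delta_j\varphi|^2w
\le8t\int|\nabla\varphi|^2w\le8t\,\bigl\||\nabla\varphi|\bigr\|_p^2 .
\end{equation}
To estimate the gradient, note that
\[
\nabla H_sf(y)=s^{-1/2}\,\E\bigl[(f(y+\sqrt s\,\gamma)-f(y))\,\gamma\bigr].
\]
Bessel's inequality and $p\ge2$ give
$\||\nabla H_sf|\|_p\le s^{-1/2}G_s(f)$. By \eqref{scale}, this is at most
$t^{-1/2}G_t(f)$. Since $\varphi=H_{s-u}H_sf$, the same bound holds for
$\nabla\varphi$. Thus the left-hand side of \eqref{good} is at most
$8G_t(f)^2$.

On a bad circle, the function $v=w^{a/2}$ satisfies
$\min v\le2^{-1/2}\max v$, because $a\ge1$. Also
$\max v-\min v\le\pi E_j|\partial_jv|$. It follows that
$\max v\le11\,E_j|\partial_jv|$, and so
$E_jw^a\le121\,E_j|\partial_jv|^2$. By \eqref{Fisher},
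\[
t\sum_j\int_{B_j}w^a\le121\,t\int|\nabla w^{a/2}|^2\le31 .
\]
H\"older's inequality now yields
\[
t\sum_j\int_{B_j}|\Delta_j\varphi|^2w\le31^{1/a}D_t(\varphi)^2\le31\,D_t(f)^2 .
\]
Substituting the two estimates in \eqref{dual} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Ros}{\rm(ii)}]
Let $m$, $s$, $F$ and $\sigma$ be as in Lemma~\ref{square}. By \eqref{scale},
$\|f-F\|_p\le2\|f-H_sf\|_p\le2m\,G_t(f)$. Hence
\begin{equation}\label{up1}
P_t(f)\le P_t(F)+4m\,G_t(f).
\end{equation}

As in \cite{AS}, we represent the Poisson integral as a limit of sums of
rarely nonzero independent terms. Let $l\ge tN$ be an integer. Let
$Z_1,\dots,Z_l$ be independent of each other and of $x$, with
$\Prob(Z_k=\pi e_j)=t/l$ for each $j$, and $Z_k=0$ otherwise. As
$l\to\infty$, the sum $Z_1+\dots+Z_l$ converges in law to $\Pi_t$ on the
finite group $\{0,\pi\}^N\subset\T^N$. Put $X_k=x+Z_1+\dots+Z_k$ and
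$L=\sum_j\Delta_j$. The variables
\[
d_k=F(X_k)-F(X_{k-1})-\frac tl\,LF(X_{k-1})\qquad(1\le k\le l)
\]
are martingale differences. Every $X_k$ is uniformly distributed, and
$\E_{k-1}d_k^2\le\sigma(X_{k-1})^2/l$. By the triangle inequality in
$L_{p/2}$,
\[
\Bigl\|\Bigl(\sum_k\E_{k-1}d_k^2\Bigr)^{1/2}\Bigr\|_p\le\|\sigma\|_p .
\]
Moreover,
\[
\sum_k\|d_k\|_p^p\le2^p\sum_k\|F(X_k)-F(X_{k-1})\|_p^p=2^pD_t(F)^p\le2^pD_t(f)^p .
\]
So \eqref{Hit} and Lemma~\ref{square} give, with a universal $C'$,
\begin{equation}\label{up2}
\Bigl\|\sum_kd_k\Bigr\|_p\le\frac{C'p}{\ln p}\bigl(D_t(f)+G_t(f)\bigr).
\end{equation}

We remove the drift by the forward--backward decomposition of Lyons and Zheng
\cite{LZ}, which was brought into embedding theory in \cite{NPSS}. Since
$Z_k=-Z_k$ in $\T^N$, the chain $(X_l,\dots,X_0)$ has the same law as
$(X_0,\dots,X_l)$. Let $\tilde d_k$ be the differences built from the reversed
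chain. Then
\[
\sum_kd_k-\sum_k\tilde d_k=2\bigl(F(X_l)-F(X_0)\bigr)+\frac tl\bigl(LF(X_l)-LF(X_0)\bigr).
\]
Thus $\|F(X_l)-F(X_0)\|_p\le\|\sum_kd_k\|_p+(t/l)\|LF\|_p$. Letting
$l\to\infty$, we see that $P_t(F)$ does not exceed the right-hand side of
\eqref{up2}. Since $m\le2\sqrt p\le2p/\ln p$, the assertion follows from
\eqref{up1}.
\end{proof}

The constant in part (ii) cannot be improved in order.

\begin{proposition}\label{opt}
For $p\ge2$, the best constant in the inequality
$P_t(f)\le C_p(D_t(f)+G_t(f))$, over all $N$, $t$ and $f$, is equivalent to
$\|K\|_{L_p\to L_p}$, that is, to $p/\ln p$, with universal constants.
\end{proposition}

\begin{proof}
Only the lower estimate needs proof. Take $f(x)=\sum_j\cos x_j$ and
$t=1/(pN)$, and let $N\to\infty$. Clearly $D_t(f)\le2$. The variables
$\cos(x_j+\sqrt t\,\gamma_j)-\cos x_j$ are independent, symmetric and bounded
in modulus by $\sqrt t\,|\gamma_j|$. Khintchine's inequality therefore gives
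$G_t(f)\le\sqrt{pt}\,\||\gamma|\|_p\to1$.

On the other hand, $f(x+\Pi_t)-f(x)=-2\sum_{j\in S}\cos x_j$, where
$S=\{j:\eta_j\text{ is odd}\}$. The law of $|S|$ tends to the Poisson law with
mean $1/p$. Let $k=\lfloor p/\ln p\rfloor$, so that $2\le k\le p$. The
probability that $|S|=k$ and $\cos x_j\ge1/2$ for all $j\in S$ tends to
\[
e^{-1/p}\frac{(3p)^{-k}}{k!}\ge e^{-1}(3p^2)^{-k}\ge e^{-5p}.
\]
Hence $\liminf P_t(f)\ge e^{-5}k$.
\end{proof}

\begin{remark}
Neither Gaussian term in Theorem~\ref{Ros} can be omitted. For
$f(x)=\cos(x_1+\dots+x_N)$ we have $P_t(f)\le2$, while $D_t(f)$ has order
$(tN)^{1/p}$. For $f(x)=\sum_j\cos x_j$ with $t=1$ and $p>2$, the quantities
$P_t(f)$ and $D_t(f)$ have orders $N^{1/2}$ and $N^{1/p}$, respectively.
\end{remark}

\section{Snowflakes of $L_q$ and sharp estimates of distortion}\label{sec4}

From now on $2\le p<\infty$ and $2<q<\infty$. We place the torus in
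$\ell_q^{2N}$ by the map
\[
\iota(y)=(\cos y_1,\sin y_1,\dots,\cos y_N,\sin y_N).
\]
For $y\in\T^N$, $z\in\R^N$ and $S\subset\{1,\dots,N\}$ we have
\begin{equation}\label{iota}
\|\iota(y+z)-\iota(y)\|_q\le\|z\|_q,\qquad
|S|^{1/q}\le\Bigl\|\iota\Bigl(y+\sum_{j\in S}\pi e_j\Bigr)-\iota(y)\Bigr\|_q\le2|S|^{1/q}.
\end{equation}
The diameter of $\iota(\T^N)$ is at most $2N^{1/q}$.

\begin{lemma}\label{test}
Let $f$ be a uniformly continuous map from $\ell_q^{2N}$ into a Banach space,
let $s>0$, and put $g(y)=f(s\iota(y))$. Let $n\in[1,N]$ and $t=n/N$. Then:
\begin{enumerate}
\item[(a)] $n^{1/p}\rho_f(s)\le D_t(g)\le2n^{1/p}\omega_f(s)$;
\item[(b)] $\frac14\rho_f\bigl(s(n/6)^{1/q}\bigr)\le P_t(g)\lesssim\omega_f(sn^{1/q})$;
\item[(c)] $G_u(g)\lesssim\omega_f(s\sqrt u\,N^{1/q})$ for all $u>0$, and
$G_\infty(g)\le2\omega_f(sN^{1/q})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) and the bound on $G_\infty(g)$ follow from \eqref{iota} and
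\eqref{subadd}. By \eqref{subadd}, a nonnegative random variable $R$
satisfies
\begin{equation}\label{mod}
\|\omega_f(R)\|_p\le(1+\|R\|_p/b)\,\omega_f(b)\qquad(b>0).
\end{equation}
Since $(\E\|\gamma\|_q^p)^{1/p}\lesssim N^{1/q}$, this gives the rest of (c).

Let $S=\{j:\eta_j\text{ is odd}\}$, so that $\Pi_t=\sum_{j\in S}\pi e_j$ in
$\T^N$. The number $|S|$ is at most $\sum_j\eta_j$, which is a Poisson
variable with mean $n\ge1$. Hence $\||S|^{1/q}\|_p\lesssim n^{1/q}$, and the
upper estimate in (b) follows from \eqref{iota} and \eqref{mod}. Further,
$|S|$ is binomial with mean $\nu=N(1-e^{-2t})/2\ge n/3$. By the Paley--Zygmund
inequality,
\[
\Prob(|S|\ge n/6)\ge\frac14\cdot\frac{\nu^2}{\nu^2+\nu}\ge\frac1{16}.
\]
As $16^{-1/p}\ge1/4$, the lower estimate in (b) follows from \eqref{iota}.
\end{proof}

We can now prove \eqref{sep}, which is the first main result of this section.

\begin{theorem}\label{moduli}
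Let $2\le p<\infty$ and $2<q<\infty$. There is a constant $C=C(p,q)$ such that
every uniformly continuous map $f\colon\ell_q\to L_p$ satisfies
\[
\frac{\rho_f(u)}{u^{q/p}}\le C\,\frac{\omega_f(v)}{v^{q/p}}\qquad\text{for all }u,v>0 .
\]
\end{theorem}

\begin{proof}
Fix $s>0$ and $n\ge1$. For $N\ge n$, apply Lemma~\ref{test} to the restriction
of $f$ to $\ell_q^{2N}$, with $t=n/N$. Restriction does not decrease $\rho_f$
and does not increase $\omega_f$. By part (c), the Gaussian terms in
Theorem~\ref{Ros} satisfy
\[
\sqrt{tN}\,G_{1/N}(g)\lesssim\sqrt n\,\omega_f(sN^{1/q-1/2}),\qquad
G_t(g)\lesssim\omega_f(s\sqrt n\,N^{1/q-1/2}).
\]
Both tend to $0$ as $N\to\infty$, because $q>2$ and $\omega_f(0+)=0$.
Combining the two parts of Theorem~\ref{Ros} with (a) and (b), and passing to
the limit, we obtain
\begin{equation}\label{both}
n^{1/p}\rho_f(s)\lesssim\omega_f(sn^{1/q}),\qquad
\rho_f\bigl(s(n/6)^{1/q}\bigr)\lesssim n^{1/p}\omega_f(s).
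\end{equation}
If $u\le v$, use the first inequality with $s=u$ and $n=(v/u)^q$. If $u>v$,
use the second with $s=v$ and $n=6(u/v)^q$.
\end{proof}

\begin{corollary}\label{main}
Let $2<q\le p<\infty$.
\begin{enumerate}
\item[(i)] The snowflake $L_q^\theta$ embeds bi-Lipschitzly into $L_p$ if and
only if $\theta=q/p$. The same is true for $\ell_q^\theta$. In particular, if
$0<\theta<1$, then neither $\ell_p^\theta$ nor $L_p^\theta$ embeds
bi-Lipschitzly into $L_p$.
\item[(ii)] Let $\psi$ be a positive nondecreasing function on $(0,\infty)$
with $\psi(0+)=0$. There is a map $f\colon L_q\to L_p$ for which
$\|f(x)-f(y)\|_p/\psi(\|x-y\|_q)$ is bounded away from $0$ and $\infty$ if and
only if $\psi(u)/u^{q/p}$ is bounded away from $0$ and $\infty$.
\item[(iii)] If $f\colon L_p\to L_p$ is uniformly continuous and $\rho_f$ is
not identically zero, then $\inf_{v>0}\omega_f(v)/v>0$.
\end{enumerate}
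\end{corollary}

\begin{proof}
The space $\ell_q$ is isometric to a subspace of $L_q$. A map as in (ii) is
uniformly continuous, and it satisfies $\rho_f\ge c_1\psi$ and
$\omega_f\le c_2\psi$ for some $c_1,c_2>0$. Thus the necessity in (i) and
(ii), as well as (iii), follows from Theorem~\ref{moduli}. The sufficiency is
\eqref{MN}.
\end{proof}

\begin{remark}
The new restriction $\theta\ge q/p$ comes from the first inequality in
\eqref{both}. The second gives another proof of Naor's bound $\theta\le q/p$
\cite{Na}, one that does not use Riesz transforms. For $q>p$, letting
$v\to\infty$ in Theorem~\ref{moduli} and using \eqref{subadd} gives
$\rho_f\equiv0$. This recovers the theorem of \cite{MN2} that $\ell_q$ does
not embed uniformly into $L_p$.
\end{remark}

We turn to finite-dimensional spaces. Theorem~\ref{Ros}(i) uses a single
Gaussian scale. For H\"older maps all scales are under control, and the
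following variant is more precise.

\begin{proposition}\label{Besov}
Let $2\le p<\infty$, and let $k_0$ be the least nonnegative integer with
$4^{k_0}\ge N$. Every $f\in L_p(\T^N;L_p)$ satisfies
\[
D_1(f)\le2G_\infty(f)+8\sum_{k=0}^{k_0}4^{k/p}\,G_{4^{-k}}(f).
\]
\end{proposition}

\begin{proof}
Consider the operator $h\mapsto(\Delta_jH_th)_{j=1}^N$ on scalar functions.
Its norm from $L_\infty$ to $\ell_\infty^N(L_\infty)$ is at most $2$. By
\eqref{Four}, its norm from $L_2$ to $\ell_2^N(L_2)$ is at most
$2\sup_k|k|e^{-t|k|^2/2}\le2t^{-1/2}$. By the Riesz--Thorin theorem,
\begin{equation}\label{RT}
D_1(H_th)\le2t^{-1/p}\|h\|_p .
\end{equation}
Fubini's theorem extends \eqref{RT} to $L_p$-valued $h$. Put $t_k=4^{-k}$.
Since $t_{k-1}=4t_k$,
\[
f=(f-H_{t_{k_0}}f)+\sum_{k=1}^{k_0}H_{t_k}(f-H_{3t_k}f)+H_1f .
\]
For the first term we use the trivial bound
$D_1(h)\le2N^{1/p}\|h\|_p\le2\cdot4^{k_0/p}\|h\|_p$. For the terms of the sum
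we use \eqref{RT} and $\|f-H_{3t_k}f\|_p\le3G_{t_k}(f)$. Finally,
$D_1(H_1f)=D_1(H_1(f-\int f))\le2G_\infty(f)$, again by \eqref{RT}.
\end{proof}

The second main result of this section is stated in terms of the exponent
\[
\kappa(r)=
\begin{cases}
\dfrac12-\dfrac1q,&0<r\le2,\\[8pt]
\dfrac1r-\dfrac1q,&2\le r\le q,\\[8pt]
\dfrac{(r-q)(q-2)}{q^2(r-2)},&r\ge q,
\end{cases}
\]
which vanishes only at $r=q$. For $r\ge1$, the quantity $d^{\kappa(r)}$ is the
order of the least distortion of a linear embedding of $\ell_q^d$ into $L_r$;
for $r>q$ see \cite{FJS,NS}.

\begin{theorem}\label{dist}
Let $2\le p<\infty$, $2<q<\infty$, $0<\theta\le1$ and $d\ge2$. If
$\theta p\ne2$, then
\[
c_p\bigl((\ell_q^d)^\theta\bigr)\asymp d^{\,\theta\kappa(\theta p)} .
\]
If $\theta p=2$, then
$d^{\,\theta\kappa(2)}/\ln d\lesssim c_p((\ell_q^d)^\theta)\lesssim d^{\,\theta\kappa(2)}$.
\end{theorem}

\begin{proof}
Put $r=\theta p$.

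We begin with the upper estimates. If $r\le2$, compose the identity
$\ell_q^d\to\ell_2^d$, which has distortion $d^{1/2-1/q}$, with an isometric
embedding of $\ell_2^\theta$ into $L_p$. If $r>2$, then by \eqref{MN} it is
enough to embed $\ell_q^d$ into $L_r$ with distortion
$\lesssim d^{\kappa(r)}$. For $r\le q$, the identity $\ell_q^d\to\ell_r^d$
does this. For $r>q$, define $n$ by $n^{1/2-1/r}=d^{1/2-1/q}$, and use the
Rosenthal-type norm
\[
\|z\|_*=\bigl(\|z\|_r^r+n^{1-r/2}\|z\|_2^r\bigr)^{1/r},
\]
which embeds isometrically into $L_r$. We have $\|z\|_r\le\|z\|_q$ and
$n^{1/r-1/2}\|z\|_2\le\|z\|_q$, so $\|z\|_*\le2\|z\|_q$. With
$\alpha=(1/q-1/r)/(1/2-1/r)$, H\"older's inequality gives
\[
\|z\|_q\le\|z\|_r^{1-\alpha}\|z\|_2^\alpha\le n^{1/q-1/r}\|z\|_*=d^{\kappa(r)}\|z\|_* .
\]

For the lower estimates, let $N=\lfloor d/2\rfloor$, and let
$f\colon\ell_q^{2N}\to L_p$ satisfy \eqref{snow} on $\ell_q^{2N}$. Then
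$\rho_f(u)\ge u^\theta$ and $\omega_f(u)\le\Lambda u^\theta$. Put
$g=f\circ\iota$.

(a) Suppose that $r\le q$. By Proposition~\ref{Besov} and Lemma~\ref{test},
\[
N^{1/p}\le D_1(g)\lesssim\Lambda N^{\theta/q}\sum_{k=0}^{k_0}4^{k(1/p-\theta/2)} .
\]
If $r>2$, the sum is bounded, and we get
$\Lambda\gtrsim N^{1/p-\theta/q}=N^{\theta\kappa(r)}$. If $r<2$, the sum has
order $N^{1/p-\theta/2}$, and we get
$\Lambda\gtrsim N^{\theta(1/2-1/q)}$. If $r=2$, the sum equals
$k_0+1\lesssim\ln d$.

(b) Suppose that $r>q$. Now define $n$ by $n^{1/2-1/r}=N^{1/2-1/q}$, so that
$1\le n\le N$, and let $t=n/N$. Theorem~\ref{Ros}(ii) and Lemma~\ref{test}
give
\[
n^{\theta/q}\lesssim P_t(g)\lesssim\Lambda\Bigl(n^{1/p}+\bigl(n^{1/2}N^{1/q-1/2}\bigr)^\theta\Bigr)
=2\Lambda\,n^{\theta/r}.
\]
Hence $\Lambda\gtrsim n^{\theta(1/q-1/r)}=N^{\theta\kappa(r)}$.
\end{proof}

\begin{remark}
We do not know whether the logarithm at $\theta p=2$ can be removed from the
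lower estimate. For all other values, Theorem~\ref{dist} says that embedding
the $\theta$-snowflake of $\ell_q^d$ into $L_p$ costs, in order, the
$\theta$th power of the cost of embedding $\ell_q^d$ linearly into
$L_{\max\{\theta p,2\}}$.
\end{remark}

\section{Two complements to the snowflake theorem}\label{sec5}

The proof of Proposition~\ref{Besov} uses nothing about the target space
except its position on an interpolation scale. It therefore applies to the
Schatten class $S_p$.

\begin{proposition}\label{Schatten}
Let $2<q<\infty$, $2\le p<\infty$ and $0<\theta\le1$, with $\theta p<q$. Then
the lower estimates of Theorem~\ref{dist} hold with $c_{S_p}$ in place of
$c_p$. In particular, for $p>2$ and $\theta<1$, the snowflake $S_p^\theta$
does not embed bi-Lipschitzly into $S_p$.
\end{proposition}

\begin{proof}
The space $L_p(\T^N;S_p)$ is the noncommutative $L_p$-space of the von Neumann
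algebra $\mathcal M=L_\infty(\T^N)\,\overline\otimes\,B(\ell_2)$. These spaces
form an isometric complex interpolation scale \cite{PX}. Each $\Delta_jH_t$ is
a convolution with a measure of total variation at most $2$. Hence the
operator $h\mapsto(\Delta_jH_th)_j$ has norm at most $2$ from $\mathcal M$ to
$\ell_\infty^N(\mathcal M)$. Inequality \eqref{Four} applies to $S_2$-valued
functions and gives the bound $2t^{-1/2}$ on $L_2(\mathcal M)$. By
interpolation, \eqref{RT} holds for $S_p$-valued functions, and hence so does
Proposition~\ref{Besov}.

Lemma~\ref{test} is valid for every target space, so part (a) of the proof of
Theorem~\ref{dist} applies without change. The last assertion follows because
$S_p$ contains $\ell_p$ isometrically.
\end{proof}

Our final result shows that the obstruction is visible on finite sets, with an
explicit rate.

\begin{proposition}\label{finite}
Let $p,q,\theta$ be as in Theorem~\ref{dist}, with $\theta p\ne2$. For every
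integer $M\ge16$ there is a set $A\subset\ell_q$ with at most $M$ points such
that
\[
c_p(A^\theta)\gtrsim\Bigl(\frac{\ln M}{\ln\ln M}\Bigr)^{\theta\kappa(\theta p)} .
\]
\end{proposition}

\begin{proof}
For $N\ge1$ let $m=2\lceil\sqrt N\,\rceil$. For $y\in\T^N$, let $[y]$ be
obtained by rounding each coordinate down to a multiple of $2\pi/m$. Put
$A=\{\iota([y]):y\in\T^N\}$. This set has $m^N$ points, and we take $N$ as
large as possible subject to $m^N\le M$. Then $N\asymp\ln M/\ln\ln M$.

Let $f\colon A\to L_p$ satisfy \eqref{snow} on $A$, and put
$g(y)=f(\iota([y]))$. Since $m$ is even, $[y+\pi e_j]=[y]+\pi e_j$. So the
bounds on $D_t(g)$, $P_t(g)$ and $G_\infty(g)$ in Lemma~\ref{test} remain
valid, with $s=1$ and with $u^\theta$ and $\Lambda u^\theta$ in place of
$\rho_f(u)$ and $\omega_f(u)$. Moreover,
\[
\|\iota([y+z])-\iota([y])\|_q\le\|z\|_q+\pi N^{1/q-1/2}.
\]
Hence $G_u(g)\lesssim\Lambda(\sqrt u\,N^{1/q})^\theta$ for all
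$u\ge1/(4N)$. Only such values of $u$ occur in the proof of the lower
estimates in Theorem~\ref{dist}. That proof therefore gives
$\Lambda\gtrsim N^{\theta\kappa(\theta p)}$.
\end{proof}

\end{document}
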